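\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erfc}{erfc}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
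\numberwithin{equation}{section}

\begin{document}

\title{Equivariant Atiyah--Patodi--Singer indices at elements of infinite order: the Selberg principle fails for reduced group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g$ be a central element of infinite order in a discrete group $\Gamma$. Its orbital integral $\tau_g$ is a bounded trace on $C^*_r\Gamma$. The Selberg principle, which here is the $C^*$-algebraic form of the Bass conjecture, predicts that $\tau_g$ vanishes on $K_0(C^*_r\Gamma)$. We disprove this. For every continuous, piecewise linear, real function $f$ on the circle, we construct a finitely generated group $\Gamma$, such an element $g$, and a Dirac-type operator $D$ on a free, cocompact $\Gamma$-manifold, with invertible boundary operator, such that
\[
\tau_{g^k}(\ind_\Gamma(D)) = \hat f(k) \qquad \text{for all } k\in\Z.
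\]
So delocalised indices and delocalised $\eta$-invariants at elements of infinite order take all complex values. The main tool is a general theorem that places prescribed infinite matrices over a group ring inside the reduced $C^*$-algebra of a larger group.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the values taken by the orbital integrals of a $K$-theoretic index. Let a discrete group $\Gamma$ act properly and cocompactly on a manifold $M$ with boundary $N$. An equivariant Dirac-type operator $D$ on $M$ with invertible boundary operator $D_N$ has an index in $K_0(C^*_r\Gamma)$ \cite{GHM}. Hochs, Wang and Wang \cite{HWW2} study this index, for locally compact groups as well, through the numbers
\begin{equation}\label{eq number}
\tau_g(\ind_\Gamma(D)),
\end{equation}
where $\tau_g$ is the sum over the conjugacy class of $g$. Under suitable conditions, they identify \eqref{eq number} with the numerical index of \cite{HWW1}. That index is an integral over the fixed-point set $M^g$, minus half of Lott's delocalised $\eta$-invariant $\eta_g(D_N)$ \cite{Lott}.

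An element $g$ of infinite order has no fixed points in any proper action. So \eqref{eq number} is zero if $N$ is empty \cite{WW}. The \emph{Selberg principle} is the assertion that $\tau_g$ vanishes on the whole $K$-theory group, whenever it is defined there. It appears in several forms.
\begin{itemize}
\item For reductive $p$-adic groups and semisimple Lie groups, and non-compact semisimple elements $g$, versions of it are proved in \cite{BB,HW}.
\item For $\C\Gamma$ and $\ell^1(\Gamma)$, it is the vanishing statement in the Bass conjecture. This follows from the Bost conjecture \cite{BCM}.
\item For $C^*_r\Gamma$, it follows from rational surjectivity of the Baum--Connes assembly map \cite{BCH}. Xie and Yu \cite{XY} use this, for conjugacy classes of polynomial growth, to show that delocalised $\eta$-invariants are algebraic numbers, and that they vanish at elements of infinite order.
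\end{itemize}

The Baum--Connes conjecture was recently disproved by OpenAI \cite{OA1,OA2,OA3}. The classes outside the image of the assembly map found there are recognised by their canonical traces, which are irrational or non-integral. Yu \cite{Yu} showed that the canonical trace can take any real value. These results concern the values of the trace at the identity element. They leave open whether the $K$-theory of $C^*_r\Gamma$ can be detected at elements of infinite order at all, although no proper action detects such elements.

Our main result, Theorem \ref{thm main}, shows that it can, and that the values are unrestricted. We take $g$ to be central, so that $\tau_g$ is bounded on $C^*_r\Gamma$ and no question of convergence arises. For every continuous, piecewise linear $f\colon \R/\Z\to\R$, we construct a finitely generated group $\Gamma$, a central element $g$ of infinite order and a class $x\in K_0(C^*_r\Gamma)$ with
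\[
\tau_{g^k}(x) = \hat f(k)\qquad\text{for all } k \in \Z.
\]
Constant functions give the irrational traces of \cite{OA3,Yu}. For every other $f$, the traces of $x$ are not those of any real linear combination of classes in the image of the assembly map. We also show that every class in $K_0(C^*_r\Gamma)$ is an index on a manifold with boundary (Theorem \ref{thm index}). Hence \eqref{eq number} and $\eta_g(D_N)$ can be any complex number.

The main step is Theorem \ref{thm matrices}, which holds for all countable groups. It says that sparse infinite matrices over a group ring, supported on projections of rapidly decreasing trace, become elements of the reduced $C^*$-algebra of a larger group. Its proof builds on several earlier ideas. Expanders were placed inside groups by Gromov \cite{Gromov} and Osajda \cite{Osajda}, and used in $K$-theory by Higson, Lafforgue and Skandalis \cite{HLS}. Encoding graph operators in an abelian extension goes back to Austin \cite{Austin}. The use of linear codes to obtain a spectral gap in such an extension comes from \cite{OA3}, and we follow the form it has in \cite{Yu}. A layered graph with voltages, and a cancellation along its layers, are used in \cite{OA1}. We use a single code along a whole infinite graph, so that arbitrary matrix entries can be prescribed between different layers, and we do this inside a central extension. A determinant argument then produces the class $x$.

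\subsection*{Outline of this paper}

The results are stated in Section \ref{sec prelim}. In Section \ref{sec graph}, we turn a given set of matrices into a labelled graph, and study the group that it defines. We add an abelian normal subgroup in Section \ref{sec gap}, and prove Theorem \ref{thm matrices}. Theorem \ref{thm main} is deduced in Section \ref{sec trace}. Section \ref{sec index}, which is independent of the construction, contains the proof of Theorem \ref{thm index}.

\section{Preliminaries and results}\label{sec prelim}

\subsection{Orbital integrals of central elements}

Let $\tau$ be the canonical trace on $C^*_r\Gamma$. For a central element $h\in\Gamma$, we have $\tau_h(a)=\tau(h^{-1}a)$. This is a bounded trace, so it induces a map $\tau_h\colon K_0(C^*_r\Gamma)\to\C$.

Suppose that $g$ is central and has infinite order. Write $\T=\R/\Z$, and identify $C^*(\langle g\rangle)$ with $C(\T)$ by sending $g$ to $e^{2\pi i\theta}$. The conditional expectation
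\[
\E\colon C^*_r\Gamma\to C(\T)
\]
is a trace, because the $k$th Fourier coefficient of $\E(a)$ is $\tau_{g^k}(a)$. It induces a map $\E\colon K_0(C^*_r\Gamma)\to C(\T,\R)$.

\subsection{Manifolds with boundary}\label{sec bdry}

We use the setting of \cite{HWW2}, for free actions. Thus $\Gamma$ acts freely, properly, isometrically and cocompactly on $M$, all structures are products near $N=\partial M$, and $D$ is an odd, equivariant, self-adjoint operator whose principal symbol is a Clifford action. Near $N$, its even-to-odd part is $\sigma(-\partial_u+D_N)$, with $u$ the outward coordinate and $\sigma$ a bundle isomorphism. If $D_N$ is invertible, then the extension of $D$ to $M\cup(N\times[0,\infty))$ is invertible modulo the localised equivariant Roe algebra. A fundamental domain identifies that algebra with $C^*_r\Gamma\otimes\mathcal K$, and the resulting index is $\ind_\Gamma(D)\in K_0(C^*_r\Gamma)$.

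For central $h\neq e$, we write $\Tr_h(a)=\Tr_\Gamma(ha)$, where $\Tr_\Gamma$ is the von Neumann trace on equivariant operators. This corresponds to $\tau_h\otimes\Tr$. The delocalised $\eta$-invariant is
\[
\eta_h(D_N)=\frac{2}{\sqrt\pi}\int_0^\infty \Tr_h(D_Ne^{-t^2D_N^2})\,dt.
\]
The integral converges at $0$ because $h$ has no fixed points, and at $\infty$ because $D_N$ is invertible.

\subsection{Elementary matrices}\label{sec elem}

Let $\N=\{1,2,\ldots\}$. The group $L_0=\bigoplus_\N\F_2$ acts on the compact group $C=\F_2\times\F_2^\N$ by
\[
l\cdot(\kappa,c)=(\kappa,c+\kappa l).
\]
Let $\hat C$ be the Pontryagin dual of $C$, and set $H=\hat C\rtimes L_0$. Let $e_n\in\C\hat C$ be the indicator function of
\[
U_n=\{(\kappa,c);\ \kappa=1,\ c_1=\cdots=c_n=0\},
\]
and let $u_n\in L_0$ be the $n$th basis vector. Then
\begin{equation}\label{eq halves}
\tau(e_n)=2^{-n-1},\qquad e_nu_ne_n=0,\qquad e_{n-1}=e_n+u_ne_nu_n.
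\end{equation}

Let $\Gamma_0$ be a countable group. Let $I$ be a set with a surjective map $n\colon I\to\N$, called the \emph{level}. We assume that the number of elements of level $n$ is bounded by a polynomial in $n$.

\begin{definition}
A matrix $b=(b_{ij})_{i,j\in I}$ over $\C[\Gamma_0\times H]$ is \emph{elementary} if it has at most one nonzero entry in every row and column, and every nonzero entry has one of the forms
\[
\begin{aligned}
b_{ij}&=a_{ij}e_{n(i)}, && \text{with } n(j)\in\{n(i),n(i)-1\};\\
b_{ij}&=a_{ij}e_{n(i)}u_{n(i)}, && \text{with } n(j)=n(i)-1.
\end{aligned}
\]
Here the elements $a_{ij}\in\C\Gamma_0$ are bounded in the $\ell^1$-norm, and the number of terms of $a_{ij}$ is bounded by a polynomial in $n(i)$.
\end{definition}

There is no condition on the word lengths of the group elements that occur.

\subsection{The main results}

\begin{theorem}\label{thm main}
Let $f\colon\T\to\R$ be continuous and piecewise linear, with finitely many corners. There are a finitely generated group $\Gamma$, a central element $g\in\Gamma$ of infinite order, and a class $x\in K_0(C^*_r\Gamma)$ such that $\E(x)=f$. Equivalently, $\tau_{g^k}(x)=\hat f(k)$ for all $k\in\Z$.
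\end{theorem}

We deduce this from the following result.

\begin{theorem}\label{thm matrices}
Let $\Gamma_0$ be a countable group, $Z<\Gamma_0$ a central subgroup, and $b^{(1)},\ldots,b^{(r)}$ elementary matrices. There are a number $n_0$, a finitely generated group $\Gamma\supset\Gamma_0\times H$ in which $Z$ is central, and elements $\xi_i\in\C\Gamma$, for $n(i)\geq n_0$, such that
\begin{equation}\label{eq xi}
\xi_i\xi_j^*=\delta_{ij}e_{n(i)},
\end{equation}
and such that for every $t$, the weakly convergent sum
\[
\Psi(b^{(t)})=\sum_{n(i),n(j)\geq n_0}\xi_i^*b^{(t)}_{ij}\xi_j
\]
lies in $C^*_r\Gamma$.
\end{theorem}

By \eqref{eq xi}, the same formula defines a $*$-homomorphism $\Psi$ into the von Neumann algebra of $\Gamma$, on all bounded matrices with entries $b_{ij}=e_{n(i)}b_{ij}e_{n(j)}$ in the von Neumann algebra of $\Gamma_0\times H$. The content of the theorem is that $\Psi(b^{(t)})$ is a \emph{norm} limit of elements of $\C\Gamma$, although the partial sums need not converge in norm.

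The next result connects Theorem \ref{thm main} to index theory.

\begin{theorem}\label{thm index}
Let $\Gamma$ be finitely generated, and let $x\in K_0(C^*_r\Gamma)$. There are a three-dimensional manifold $M$ and an operator $D$ as in Subsection \ref{sec bdry}, with $D_N$ invertible, such that $\ind_\Gamma(D)=x$, and $\eta_h(D_N)=-2\tau_h(x)$ for all central $h\neq e$.
\end{theorem}

\begin{corollary}\label{cor values}
Let $z_1,\ldots,z_m$ be any complex numbers. There are a finitely generated group $\Gamma$, a central element $g$ of infinite order, and $M$ and $D$ as in Subsection \ref{sec bdry}, with $D_N$ invertible, such that
\[
\tau_{g^k}(\ind_\Gamma(D))=-\tfrac12\eta_{g^k}(D_N)=z_k\qquad\text{for } k=1,\ldots,m.
\]
\end{corollary}
\begin{proof}
The real-linear map $f\mapsto(\hat f(1),\ldots,\hat f(m))$ from piecewise linear functions to $\C^m$ has dense image, so it is onto. Now apply Theorems \ref{thm main} and \ref{thm index}.
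\end{proof}

For example, if $f(\theta)$ is the distance from $\theta$ to $\Z$, then \eqref{eq number} equals $-1/\pi^2$.

\begin{corollary}
There is a countable group with a central element $g$ of infinite order for which $\E(K_0(C^*_r\Gamma))$ is dense in $C(\T,\R)$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm main} to a countable dense set of functions, and amalgamate the resulting groups over $\langle g\rangle$.
\end{proof}

\begin{remark}
Some regularity of $f$ is necessary. Every projection over $C^*_r\Gamma$ is equivalent to a spectral projection of a self-adjoint matrix over $\C\Gamma$ with a gap in its spectrum. By polynomial approximation, the latter is within $O(e^{-an})$ of a matrix with $O(e^{bn})$ terms, for some $a,b>0$. By H\"older's inequality, its coefficients are in $\ell^p$ for some $p<2$. So $\hat f\in\ell^p(\Z)$ for some $p<2$, which is false for general continuous functions.
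\end{remark}

\begin{remark}
Our groups contain elements of order two, and we do not obtain torsion-free examples. The operator $D_N$ is made invertible by a term of order zero, so we make no claim about $\eta$-invariants of metrics of positive scalar curvature. The spectral gap used below holds in the regular representation, and we make no claim about maximal group $C^*$-algebras.
\end{remark}

\section{A labelled graph and its group}\label{sec graph}

We start the proof of Theorem \ref{thm matrices}. Every elementary matrix is a linear combination of four for which the $a_{ij}$ have nonnegative coefficients with sum at most $1$. So we assume that the $b^{(t)}$ have this property. Fix $K\geq1$ such that $n^K$ bounds both polynomials in Subsection \ref{sec elem} for large $n$.

All constants below are independent of $n_0$. That number is chosen last, and is taken large enough for the inequalities that we use. We discard the indices of level less than $n_0$, and write
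\[
\tilde L=\Gamma_0\times L_0,\qquad L=\tilde L/Z.
\]

\subsection{The graph}

We use the Ramanujan graphs of \cite{LPS}, of level $3^k$; see Chapter 7 of \cite{Lubotzky}. For every prime $q\equiv1\pmod 4$, there are a free group $F$ of rank $(q+1)/2$ and normal subgroups $F=F_0\supset F_1\supset\cdots$, with $[F_k:F_{k+1}]\leq27$, such that the Cayley graph of $F/F_k$ has girth at least $2k\log_q3$ and second largest eigenvalue at most $2\sqrt q$. The girth bound implies that $|F/F_k|\geq2^k$ for large $k$.

We call the free generators of $F$ \emph{letters}. Reserve $27(r+2)$ of them, denoted by $s_{t,m}$ for $t\leq r+2$ and $m\leq 27$, and call the others \emph{internal}. The Cayley graph of $F/F_k$ with respect to the internal letters has degree $d=q+1-54(r+2)$. Its second largest eigenvalue is at most $2\sqrt q+54(r+2)$. We fix $q$ so large that
\begin{equation}\label{eq expander}
2\sqrt q+54(r+2)\leq d/10.
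\end{equation}
For $i\in I$, let the \emph{block} $X_i$ be a copy of this graph with $k=\lfloor(K+1)\log_2n(i)\rfloor$. Then $|X_i|\geq n(i)^{K+1}/2$, and $|X_i|$ is bounded by a polynomial in $n(i)$.

If $n(j)\in\{n(i),n(i)-1\}$, then the quotient map $v\mapsto\bar v$ from $X_i$ to $X_j$ has fibres with at most $27$ points. Number the points in each fibre. The \emph{link of type $t$} from $v\in X_i$ to $X_j$ is an edge from $v$ to $\bar vs_{t,m}$ carrying the letter $s_{t,m}$, where $m$ is the number of $v$.

The graph $T$ is the disjoint union of the blocks, together with certain links. Each edge $a$ has a \emph{voltage} $\vol(a)\in\tilde L$, which is inverted if the edge is reversed. Edges inside blocks have trivial voltage. The links are as follows.
\begin{itemize}
\item For $t\leq r$, write each nonzero entry as $b^{(t)}_{ij}=\sum_{h\in\tilde L}c_h\,e_{n(i)}h$. For each $h$, draw $\lfloor c_h\sqrt{|X_i||X_j|}\rfloor$ links of type $t$ and voltage $h$ from $X_i$ to $X_j$. We let all these links start at different vertices, which is possible since $\sum_hc_h\leq1$.
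\item List $I$ as $i_1,i_2,\ldots$, in order of nondecreasing level. Draw one link of type $r+1$ and trivial voltage from each $X_{i_{m+1}}$ to $X_{i_m}$.
\item List $\tilde L$ as $h_1,h_2,\ldots$. Draw one link of type $r+2$ and voltage $h_m$ from each $X_{i_m}$ to itself.
\end{itemize}
Then $T$ is connected. For a base point $v_0$, multiplying voltages along paths gives a surjection $\vol\colon\pi_1(T,v_0)\to\tilde L$. For $t\leq r$, we have
\begin{equation}\label{eq rounding}
\Bigl\|b^{(t)}_{ij}-\frac{1}{\sqrt{|X_i||X_j|}}\sum_a e_{n(i)}\vol(a)\Bigr\|\leq\frac{n(i)^K}{|X_j|}=O(1/n(i)),
\end{equation}
where $a$ runs over the links of type $t$ from $X_i$ to $X_j$.

Every vertex has at most one incoming and one outgoing edge with a given letter. So a path is determined by its letters and any one of its vertices, and a reduced path spells a reduced word. The vertices of $X_i$ are said to have level $n(i)$. Levels change by at most one along an edge.

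\begin{lemma}\label{lem girth}
There is a $\delta\in(0,1]$ such that every nontrivial reduced closed path in $T$, based at a vertex of level $n$, has length at least $\delta\log_2n$.
\end{lemma}
\begin{proof}
If the length is at most $\log_2n$, then the path only visits blocks $F/F_k$ with $k\geq k_0=\lceil\log_2n\rceil$. Projecting these to $F/F_{k_0}$, we see that the path spells a nontrivial element of $F_{k_0}$. So its length is at least $2k_0\log_q3$.
\end{proof}

\subsection{A labelling}

Fix $\varepsilon>0$ such that
\begin{equation}\label{eq eps}
\varepsilon\leq\delta/16,\qquad 5\varepsilon\log_2(q+1)\leq1/2.
\end{equation}
The following lemma adapts Osajda's argument \cite{Osajda} to a connected, infinite graph.

\begin{lemma}\label{lem colour}
The vertices of $T$ can be coloured with finitely many colours, their number independent of $n_0$, so that the following holds. If two reduced paths have the same letters and colours, and one of them has a vertex of level $n$ and length at least $\varepsilon\log_2n$, then the paths are equal.
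\end{lemma}
\begin{proof}
For a vertex $v$ of level $n$, set $j(v)=\lfloor\log_2n\rfloor$. Let $\Theta_j$ be the subgraph spanned by the vertices with $j(v)\in\{j,j+1\}$, for $j\geq\lfloor\log_2n_0\rfloor-1$. It has at most $c^j$ vertices, for a constant $c$. Set $l_j=\lfloor\varepsilon j\rfloor$.

We regard the graphs $\Theta_j$ as disjoint, and successively choose colourings $\chi_j$ of them with $m_0$ colours. Colour $\Theta_j$ at random. For $i\leq j$, a \emph{bad event of kind $i$} is that two given distinct reduced paths with $l_i$ vertices and the same letters, one in $\Theta_i$ and one in $\Theta_j$, have the same colours. By Lemma \ref{lem girth}, such paths do not repeat vertices. They also differ at every position. So the event has probability at most $m_0^{-l_i/2}$, and it depends on at most $2l_i$ vertices.

A vertex is involved in at most $l_i(q+1)^{l_i}c^i\leq B^{l_i}$ events of kind $i$, for a constant $B$. Give these events the weight $(4B)^{-l_i}$. The total weight at a vertex is then at most $\sum_i4^{-l_i}\leq1/4$. The Lov\'asz local lemma (Lemma 5.1.1 in \cite{AS}) shows that all bad events can be avoided if
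\[
m_0^{-l_i/2}\leq(4B)^{-l_i}(3/4)^{2l_i}.
\]
This holds for $m_0\geq64B^2$.

Give $v\in T$ the colour $(\chi_{j(v)-1}(v),\chi_{j(v)}(v),j(v)\bmod3)$. Suppose that two distinct paths violate the conclusion. Exchanging them and decreasing $n$ if necessary, we may assume that the vertex of level $n$ on the first corresponds to a vertex of level at least $n$ on the second. Take corresponding subpaths of length $\lfloor\varepsilon\log_2n\rfloor$ through these vertices. On each, $j(v)$ takes one value or two consecutive values. Let $i$ and $j$ be the least values. Since the residues modulo $3$ agree, we have $i\leq j$, and the $\chi_i$-colours of the first subpath equal the $\chi_j$-colours of the second. The subpaths have at least $l_i$ vertices, so a bad event has occurred.
\end{proof}

The \emph{label} of an edge consists of its letter and the colours of its two ends. Let $S$ be the finite set of labels that occur.

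\subsection{Sheets}

Let $\tilde T\to T$ be the connected cover with deck group $L$ defined by the voltages, with the labels and levels pulled back from $T$. Set
\[
\Lambda=\langle S\mid\text{labels of closed paths in }\tilde T\rangle,
\]
and let $\cX$ be its Cayley graph. A \emph{piece} is a reduced path in $\tilde T$ whose label also occurs on a path with a different projection to $T$. By Lemma \ref{lem colour}, a piece through a vertex of level $n$ is shorter than $\varepsilon\log_2n$. By Lemma \ref{lem girth} and \eqref{eq eps}, a piece contained in a simple closed path $\rho$ is therefore shorter than $|\rho|/16$.

So $\tilde T$ satisfies the graphical small cancellation condition $Gr'(1/16)$. We use two standard consequences; see Section 2 of \cite{GS}, and Section V.4 of \cite{LS} for the second.
\begin{itemize}
\item[(S1)] Every label-preserving map $\tilde T\to\cX$ is an embedding. We call the images \emph{sheets}.
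\item[(S2)] (Greendlinger's lemma.) Every nontrivial, cyclically reduced closed path in $\cX$ has a subpath that is more than half of a simple closed path in a sheet.
\end{itemize}
Let $Q_0$ be the sheet obtained by sending a lift of $v_0$ to the identity. The deck group embeds in $\Lambda$, and by Lemma \ref{lem colour} it is the stabiliser of $Q_0$. The sheets are the translates of $Q_0$, and they cover $\cX$. A reduced path that lies in two different sheets is a piece.

The next result is a property of Cohen--Lyndon type. Compare \cite{AD}, and the overlap estimates in \cite{Yu}.

\begin{proposition}\label{prop order}
The sheets can be well-ordered, starting with $Q_0$, so that for every sheet $Q\neq Q_0$, the intersection $B_Q$ of $Q$ with the union of its predecessors has the following properties.
\begin{itemize}
\item[(a)] It is a tree, and projects injectively into a ball in $T$ of radius $5\varepsilon\log_2n$ around a vertex of some level $n$.
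\item[(b)] Every edge of $Q$ with both ends in $B_Q$ lies in $B_Q$. Every other vertex of $Q$ is joined to $B_Q$ by at most one edge of $Q$.
\end{itemize}
\end{proposition}
\begin{proof}
Call two sheets adjacent if they meet. Choose a well-ordering in which the resulting distance from $Q_0$ is nondecreasing. Then $B_Q$ is nonempty. We first show that any two vertices $y,y'\in B_Q$ are joined in $B_Q$ by a path made of at most four pieces.

Choose predecessors of $Q$ containing $y$ and $y'$, and join each of them to $Q_0$ by a shortest chain of sheets. All sheets in these two chains precede $Q$. We obtain a closed path $\zeta=\alpha_0\alpha_1\cdots\alpha_m$, where $\alpha_0$ runs from $y$ to $y'$ in $R_0=Q$, and $\alpha_1,\ldots,\alpha_m$ lie in the successive sheets $R_1,\ldots,R_m$ of the chains. A sheet meets at most three members of a shortest chain. So it meets $R_i$ for at most seven indices $i$.

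Keeping their end points fixed, choose reduced paths $\alpha_i\subset R_i$ such that the cyclic reduction $\bar\zeta$ of $\zeta$ is as short as possible. Suppose that $\bar\zeta$ is nontrivial. By (S2), it has a subpath $\beta$ that is more than half of a simple closed path $\rho$ in a sheet $R$. This subpath is a concatenation of at most eight subpaths of the $\alpha_i$. They cannot all be pieces, since pieces in $\rho$ are shorter than $|\rho|/16$. So some edge of $\beta$ comes from a path $\alpha_i$ with $R_i=R$. In $\alpha_i$, replace this edge by the path that goes the other way around $\rho$. After reduction, this replaces $\beta$ by the shorter, complementary part of $\rho$, a contradiction.

So $\bar\zeta$ is trivial, and $\alpha_0$ is the reduction of $(\alpha_1\cdots\alpha_m)^{-1}$. The sheet $Q$ meets at most two members of each chain. Hence $\alpha_0$ lies in $B_Q$, and consists of at most four pieces.

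If $y$ has level $n$ in $Q$, then the length of $\alpha_0$ is less than $4\varepsilon\log_2(2n)\leq5\varepsilon\log_2n$. Any failure of (a) or (b) would now give a nontrivial reduced closed path in $T$, based at the projection of $y$, of length at most $10\varepsilon\log_2n+2$. This contradicts Lemma \ref{lem girth}.
\end{proof}

\subsection{A central extension}

\begin{lemma}\label{lem central}
There is a central extension $\tilde\Lambda$ of $\Lambda$ by $Z$, generated by $S$, in which the preimage of $L$ is $\tilde L$. There are elements $\gamma_v\in\tilde\Lambda$, for the vertices $v$ of $T$, such that for every edge $a$ from $v$ to $w$ with label $s$,
\begin{equation}\label{eq edge}
\gamma_vs=\vol(a)\gamma_w.
\end{equation}
The vertices of $Q_0$ over $v$ are the images in $\Lambda$ of the elements $l\gamma_v$, for $l\in\tilde L$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop order}, the graph $\cX$ is built by attaching sheets along trees. Hence $H_1(\cX;\Z)=\bigoplus_QH_1(Q;\Z)$. The voltages of closed paths define an $L$-invariant homomorphism $H_1(Q_0;\Z)\to Z$. It therefore extends to a $\Lambda$-invariant homomorphism $H_1(\cX;\Z)\to Z$.

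Let $F(S)$ be the free group on $S$. We obtain a conjugation-invariant homomorphism $\nu$ from the kernel $\pi_1(\cX)$ of $F(S)\to\Lambda$ to $Z$. Set
\[
\tilde\Lambda=(F(S)\times Z)/\{(w,\nu(w)^{-1});\ w\in\pi_1(\cX)\}.
\]
This is a central extension of $\Lambda$ by $Z$, in which the label of a closed path in $\tilde T$ equals its voltage. So the label map $\lab\colon\pi_1(T,v_0)\to\tilde\Lambda$ factors through $\vol$. The resulting map $\tilde L\to\tilde\Lambda$ is the identity on $Z$, and induces the embedding of $L$ in $\Lambda$. Hence it is injective, and $S$ generates $\tilde\Lambda$. Finally, set $\gamma_v=\vol(\alpha)^{-1}\lab(\alpha)$, for any path $\alpha$ from $v_0$ to $v$. This does not depend on $\alpha$, and has the stated properties.
\end{proof}

\section{Infinite matrices in a reduced group $C^*$-algebra}\label{sec gap}

In this section, we construct the group $\Gamma$ and prove Theorem \ref{thm matrices}. The key step is the spectral gap in Proposition \ref{prop gap}.

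\subsection{A code}

The \emph{star} of a vertex $v$ of $T$ is the subset of $S^{\pm1}$ formed by the labels of the oriented edges leaving $v$. Assign distinct nonzero vectors in a space $Y=\F_2^m$ to the subsets of $S^{\pm1}$. Let $y_v\in Y$ be the vector assigned to the star of $v$, and let $Y_0$ be the set of all $y_v$. We take $m$ so large that $|Y|\geq2^{30}|Y_0|$.

For every vertex $v$ of level $n$, we will choose a linear map $\phi_v\colon\F_2^\N\to Y$ that only depends on the first $n$ coordinates. For $z=(\kappa,c)\in C$, we write
\[
z[v]=\kappa y_v+\phi_v(c).
\]
If $z\in U_{n(i)}$, then $z[v]=y_v$ for all $v\in X_i$.

\begin{lemma}\label{lem code}
The maps $\phi_v$ can be chosen so that
\begin{itemize}
\item[(a)] if $z\notin U_{n(i)}$, then $z[v]\in Y_0$ for at most a tenth of the vertices $v\in X_i$;
\item[(b)] for every ball $B$ as in Proposition \ref{prop order}(a), the map $(\phi_v)_{v\in B}\colon\F_2^\N\to Y^B$ is onto.
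\end{itemize}
\end{lemma}
\begin{proof}
Choose the maps independently and uniformly at random. In (a), write $n=n(i)$. If $c_1=\cdots=c_n=0$, then $\kappa=0$, so $z[v]=0\notin Y_0$. Otherwise, the vectors $z[v]$ are independent and uniformly distributed. So (a) fails for $i$ with probability at most
\[
2^{n+1}\,2^{|X_i|}\,(2^{-30})^{|X_i|/10}\leq2^{1-n}.
\]
By \eqref{eq eps}, a ball as in (b) has $O(\sqrt n)$ vertices, and their levels are at least $n/2$. So (b) fails for this ball with probability at most $2^{m|B|-\lfloor n/2\rfloor}$. There are polynomially many indices and vertices of each level. So for large $n_0$, all these probabilities add up to less than $1$.
\end{proof}

The group $\tilde L$ acts on $C$ through $L_0$. The \emph{codeword} of $z\in C$ is the function $l\gamma_v\mapsto(l^{-1}z)[v]$ on $Q_0$. It depends linearly and $L$-equivariantly on $z$. It also determines $z$: if the codeword is zero, then $z+(1,0)$ lies in every $U_n$ by Lemma \ref{lem code}(a), so $z=0$.

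Let $\Lambda$ act on $Y^\Lambda$ by left translation, and set
\[
\Omega=\{\omega\in Y^\Lambda;\ (\lambda^{-1}\omega)|_{Q_0}\text{ is a codeword for all }\lambda\in\Lambda\}.
\]
This is a $\Lambda$-invariant, compact abelian group. Restriction to $Q_0$ defines a continuous, $L$-equivariant homomorphism $\varrho\colon\Omega\to C$, and
\begin{equation}\label{eq omega}
\omega(\lambda\gamma_v)=\varrho(\lambda^{-1}\omega)[v].
\end{equation}

\begin{lemma}\label{lem onto}
The map $\varrho$ is surjective.
\end{lemma}
\begin{proof}
Start with a given codeword on $Q_0$, and extend it over the other sheets in the order of Proposition \ref{prop order}. On a sheet $Q$, values have been assigned exactly on $B_Q$. The elements $(0,c)\in C$ are fixed by $L$. So by Proposition \ref{prop order}(a) and Lemma \ref{lem code}(b), the codeword of one of them, translated to $Q$, takes these values.
\end{proof}

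We define
\[
\Gamma=\hat\Omega\rtimes\tilde\Lambda,
\]
where $\tilde\Lambda$ acts through $\Lambda$. This group is generated by $S$ and the $m$ coordinate characters of $\omega(e)$. The subgroup $Z$ is central. By Lemma \ref{lem onto}, the group $\Gamma$ contains $\hat C\rtimes\tilde L=\Gamma_0\times H$.

\subsection{A spectral gap}

We have $C^*_r\Gamma=C(\Omega)\rtimes_r\tilde\Lambda$. For $\omega\in\Omega$, this algebra acts on $\ell^2(\tilde\Lambda)$ by
\[
(\pi_\omega(a)\psi)(\lambda)=a(\lambda^{-1}\omega)\psi(\lambda),\qquad(\pi_\omega(\gamma)\psi)(\lambda)=\psi(\lambda\gamma),
\]
for $a\in C(\Omega)$ and $\gamma\in\tilde\Lambda$. The regular representation of $\Gamma$ is the direct integral of these representations over $\Omega$.

For $s\in S^{\pm1}$, let $f_s\in\C\hat\Omega$ be the indicator function of the set of those $\omega$ for which $\omega(e)$ is the vector of a star containing $s$. Set
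\[
A=\sum_sf_s\,s\,f_{s^{-1}}\in\C\Gamma,
\]
where $s$ runs over the elements of $S^{\pm1}$ with internal letters. Then $\pi_\omega(A)$ is the adjacency operator of a graph $\tilde\cG_\omega$ on $\tilde\Lambda$, of degree at most $d$. This graph covers a subgraph $\cG_\omega$ of $\cX$. At both ends of an edge of $\cG_\omega$, the function $\omega$ takes values in $Y_0$.

For $\lambda\in\tilde\Lambda$ and $i\in I$, consider the copy $X_{\lambda,i}=\{\lambda\gamma_v;\ v\in X_i\}$ of $X_i$. We call it \emph{active} if $\varrho(\lambda^{-1}\omega)\in U_{n(i)}$. In that case, $\omega(\lambda\gamma_v)=y_v$ for all $v\in X_i$, so $X_{\lambda,i}$ is a connected component of $\tilde\cG_\omega$. If two active copies share a vertex $\lambda\gamma_v=\lambda'\gamma_w$, then they are the same labelled graph. Arbitrarily long reduced paths from $v$ and $w$ then have the same labels. So $v=w$ by Lemma \ref{lem colour}, and $\lambda=\lambda'$. This holds for all $\omega$, which means that
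\begin{equation}\label{eq orth}
e_{n(i)}\gamma_v\gamma_w^{-1}e_{n(j)}=\delta_{vw}e_{n(i)}\qquad\text{for } v\in X_i,\ w\in X_j.
\end{equation}

\begin{proposition}\label{prop gap}
The spectrum of $A$ in $C^*_r\Gamma$ is contained in $[-d,d/2]\cup\{d\}$. The $d$-eigenspace of $\pi_\omega(A)$ is spanned by the indicator functions of the active copies.
\end{proposition}
\begin{proof}
On the active copies, the claims follow from \eqref{eq expander}. It remains to show that the rest of $\tilde\cG_\omega$ has an adjacency operator of norm at most $d/2$.

Assign every vertex and edge of $\cX$ to the first sheet containing it. By Proposition \ref{prop order}(b), an edge assigned to $Q$ has either one end or both ends assigned to $Q$. Split the remaining edges of $\cG_\omega$, and their lifts, into two sets accordingly.

Orient each edge of the first kind towards its end in $B_Q$. By Proposition \ref{prop order}(b), every vertex has at most one outgoing edge. It has at most $d$ incoming edges. By the Schur test, these edges contribute an operator of norm at most $2\sqrt d\leq d/10$.

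An edge of the second kind has an internal letter, so it lies in a copy of a block inside $Q$. This copy is not active. The edges of the second kind therefore form a vertex-disjoint union of subgraphs of inactive copies, and these lift isomorphically to $\tilde\Lambda$. By \eqref{eq omega} and Lemma \ref{lem code}(a), each subgraph is supported on at most a tenth of its block. If $\psi$ is a unit vector with such a support, then its projection onto the constants has squared norm at most $1/10$. By \eqref{eq expander}, the largest eigenvalue of the subgraph, which is its norm, is at most $d/10+d/10$.

The total is at most $3d/10$.
\end{proof}

\subsection{Proof of Theorem \ref{thm matrices}}

Set
\[
\xi_i=|X_i|^{-1/2}\sum_{v\in X_i}e_{n(i)}\gamma_v.
\]
Then \eqref{eq xi} follows from \eqref{eq orth}. The operator $\pi_\omega(\xi_i^*\xi_i)$ projects onto the span of the indicator functions of the active copies of $X_i$. So by Proposition \ref{prop gap}, the strong sum $p=\sum_i\xi_i^*\xi_i$ is the spectral projection of $A$ at the isolated point $d$. In particular, $p\in C^*_r\Gamma$.

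For $t\leq r$, let $A_t=\sum_sf_s\,s\in\C\Gamma$, where $s\in S$ runs over the labels of links of type $t$. For $v\in X_i$, the element $e_{n(i)}\gamma_vf_s$ equals $e_{n(i)}\gamma_v$ if $s$ is in the star of $v$, and is zero otherwise. So by \eqref{eq edge},
\[
\xi_iA_t=|X_i|^{-1/2}\sum_ae_{n(i)}\vol(a)\gamma_{w(a)},
\]
where $a$ runs over the links of type $t$ starting in $X_i$, and $w(a)$ is the end point of $a$. If $w(a)\in X_j$, then
\[
e_{n(i)}\vol(a)=e_{n(i)}\vol(a)e_{n(j)},
\]
by \eqref{eq halves} and the definition of elementary matrices. Using \eqref{eq orth} again, we find that for all $i$ and $j$,
\[
\xi_iA_t\xi_j^*=\frac1{\sqrt{|X_i||X_j|}}\sum_ae_{n(i)}\vol(a),
\]
where $a$ now runs over the links of type $t$ from $X_i$ to $X_j$.

Let $\tilde b$ be the matrix with these entries. Then $\Psi(\tilde b)=pA_tp\in C^*_r\Gamma$. The matrix $b^{(t)}-\tilde b$ has at most one nonzero entry in every row and column, and its entries tend to zero by \eqref{eq rounding}. So it is a norm limit of finite matrices over $\C[\Gamma_0\times H]$, which $\Psi$ maps into $\C\Gamma$. Hence $\Psi(b^{(t)})\in C^*_r\Gamma$. \qed

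\section{The trace of the class}\label{sec trace}

We now prove Theorem \ref{thm main}. We take $\Gamma_0=Z=\langle g\rangle\cong\Z$, and consider the unitaries
\[
w_n=\exp(2\pi i\,2^{n+1}f)\in C(\T).
\]
They satisfy $w_{n-1}^2=w_n$. Their $\ell^1$-norms are unbounded in general, so they cannot be used as entries of an elementary matrix. We first cut them into functions that can.

\subsection{Localising on the circle}

\begin{lemma}\label{lem sample}
Let $c>0$. There is a sequence $\varepsilon_n\to0$ with the following property. Suppose that $\psi\in C(\T)$ is supported in an arc of length $\ell\geq2^{-n}/c$, that $|\psi|\leq1$, and that $\psi$ has Lipschitz constant at most $c/\ell$. Then for all $k\in\Z$, the function $g^k\psi$ is uniformly within $\varepsilon_n$ of an element of $\C\langle g\rangle$ with at most $n^2$ terms and $\ell^1$-norm at most $3+c$.
\end{lemma}
\begin{proof}
We may assume that $k=0$ and that $n$ is large. Since $|\hat\psi(j)|\leq\ell$, the terms with $|j|\leq1/\ell$ contribute at most $3$ to $\|\hat\psi\|_1$. By the Cauchy--Schwarz inequality, the others contribute at most $2\sqrt\ell\,\|\psi'\|_2/2\pi\leq c$.

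Let $\alpha=\sum_j\alpha_jg^j$ be the Fej\'er mean of $\psi$ of order $8^n$. Then $\|\alpha\|_1\leq3+c$, and $\|\alpha-\psi\|_\infty=O(n4^{-n})$. If $\alpha\neq0$, consider the random monomial that equals $\|\alpha\|_1\,\alpha_jg^j/|\alpha_j|$ with probability $|\alpha_j|/\|\alpha\|_1$. Let $\beta$ be the average of $n^2$ independent copies of it. By Hoeffding's inequality, the probability that $|\alpha-\beta|>n^{-1/4}$ at a given point is at most $4\exp(-n^{3/2}/4(3+c)^2)$. So for some outcome, $|\alpha-\beta|\leq n^{-1/4}$ at $8^{n+1}$ equally spaced points. By Bernstein's inequality, $\|\alpha-\beta\|_\infty\leq2n^{-1/4}$.
\end{proof}

Let $V\subset\T$ be a finite set with at least three points, containing the corners of $f$. Set
\[
I_n=V\cup\{\theta\pm2^{-j};\ \theta\in V,\ 1\leq j\leq n\}.
\]
This set has $O(n)$ points. Near a point of $V$, it consists of that point and two geometric progressions, and away from $V$ it is independent of large $n$. So adjacent gaps in $I_n$ have uniformly bounded ratios, and all gaps are bounded below by a constant times $2^{-n}$.

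Let $I$ be the disjoint union of the sets $I_n$, where $I_n$ has level $n$. For $i\in I_n$, let $\varphi_i$ be the function that is $1$ at $i$, zero at the other points of $I_n$, and linear on the gaps. Then
\begin{equation}\label{eq hats}
1/2\leq\sum_{i\in I_n}\varphi_i^2\leq1.
\end{equation}

\begin{lemma}\label{lem entries}
There is a $c>0$ such that for all $n$, all $i\in I_n$ and all $j\in I_n\cup I_{n-1}$, the functions $\varphi_i\varphi_j$ and $\varphi_i\varphi_jw_n$ are of the form $g^k\psi$ in Lemma \ref{lem sample}. The support of each $\varphi_i$ meets a bounded number of supports of the same or an adjacent level.
\end{lemma}
\begin{proof}
Let $\ell$ be the length of the support of $\varphi_i$. On this support, $\varphi_i$ and $\varphi_j$ have Lipschitz constants $O(1/\ell)$. If $i\in V$, then $\ell\leq2^{1-n}$, so the same is true for $w_n$. If $i\notin V$, then $2^{n+1}f$ is linear on the support. If $k$ is the integer part of its slope, then $g^{-k}w_n$ has Lipschitz constant at most $2\pi$ there. The last claim holds because $I_n$ is obtained from $I_{n-1}$ by adding a bounded number of points.
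\end{proof}

\subsection{Three operators}

Consider the following matrices, with rows and columns indexed by the levels. The matrix $w$ is diagonal, with entries $w_ne_n$. The matrices $R_0$ and $R_1$ have the entries $e_n$ and $e_nu_n$, respectively, in position $(n,n-1)$, and zeros elsewhere. We write $\mathbf 1$ for the diagonal matrix with entries $e_n$. Let $\Phi$ be the $I\times\N$ matrix with entry $\varphi_ie_{n(i)}$ in position $(i,n(i))$, and zeros elsewhere.

Let $y\in\{\mathbf 1,w,R_0,R_1\}$. By Lemma \ref{lem entries}, the matrix $\Phi y\Phi^*$ has a bounded number of nonzero entries in every row and column. So it is a finite sum of matrices with at most one. By Lemmas \ref{lem sample} and \ref{lem entries}, each summand is an elementary matrix plus a norm limit of finite matrices over $C^*_r(\Gamma_0\times H)$.

Apply Theorem \ref{thm matrices} to all these elementary matrices. From now on, we delete the rows and columns of level less than $n_0$. We obtain a finitely generated group $\Gamma$, in which $g$ is central and has infinite order, such that the four operators $\Psi(\Phi y\Phi^*)$ lie in $C^*_r\Gamma$.

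By \eqref{eq hats}, the spectrum of $\Phi\Phi^*$ lies in $\{0\}\cup[1/2,1]$. So $J=(\Phi\Phi^*)^{-1/2}\Phi$ satisfies $J^*J=\mathbf 1$, where the inverse square root is a continuous function of $\Phi\Phi^*$, taken to be zero at $0$. Hence
\[
y\mapsto\Psi(JyJ^*)
\]
is a $*$-homomorphism that maps $\mathbf 1$, $w$, $R_0$ and $R_1$ into $C^*_r\Gamma$. It commutes with multiplication by $C(\T)$. We denote the images by the same symbols. Let $p_0$ be the image of the matrix with the single entry $e_{n_0}$, in position $(n_0,n_0)$.

\begin{lemma}\label{lem relations}
Set $w'=R_0wR_0^*$. Then for $a,b\in\{0,1\}$,
\[
R_0^*R_0+R_1^*R_1=\mathbf 1,\quad R_aR_b^*=\delta_{ab}(\mathbf 1-p_0),\quad R_aw=w'R_a,\quad(w')^2=(\mathbf 1-p_0)w.
\]
Furthermore, $\E(p_0)=2^{-n_0-1}$.
\end{lemma}
\begin{proof}
The first two relations are \eqref{eq halves}. The matrix $w'$ is diagonal, with entries $w_{n-1}e_n$ for $n>n_0$, and this gives the other two. Since $\E$ is a trace, \eqref{eq xi} implies that $\E(\Psi(b))=\sum_i\E(b_{ii})$ for finite matrices $b$. The diagonal entries of the matrix that defines $p_0$ add up to $e_{n_0}$, and $\E(e_{n_0})=2^{-n_0-1}$.
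\end{proof}

\subsection{Proof of Theorem \ref{thm main}}

Let $U_\infty$ be the stable unitary group of $C^*_r\Gamma$, and $U^0_\infty$ its identity component. The determinant of de la Harpe and Skandalis \cite{HS} associated to the trace $\E$ is a group homomorphism
\[
\Delta\colon U^0_\infty\to C(\T,\R)/\E(K_0(C^*_r\Gamma)),
\]
such that $\Delta(e^{2\pi ia})=\E(a)$ for self-adjoint $a\in C^*_r\Gamma$. No closure is taken in this quotient. Every commutator in $U_\infty$ is a commutator in $U^0_\infty$, because
\[
[a,b]\oplus1\oplus1=[a\oplus a^{-1}\oplus1,\ b\oplus1\oplus b^{-1}].
\]
So $\Delta$ vanishes on the commutator subgroup of $U_\infty$.

Consider the unitaries
\[
W=w+(1-\mathbf 1),\qquad W'=w'+p_0+(1-\mathbf 1)
\]
in $C^*_r\Gamma$. By Lemma \ref{lem relations}, the column with entries $R_0$ and $R_1$ is a partial isometry from $\mathbf 1$ to $(\mathbf 1-p_0)\oplus(\mathbf 1-p_0)$ that intertwines $w$ and $w'\oplus w'$. Dilating it to a unitary, we see that $W$ is conjugate to $W'\oplus W'$ in $U_\infty$. The latter equals $(W')^2$ modulo commutators. So
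\[
W(W')^{-2}=\exp(2\pi i\,2^{n_0+1}fp_0)
\]
is a product of commutators, and its determinant is zero. But that determinant is the class of $2^{n_0+1}f\,\E(p_0)=f$. Hence $f\in\E(K_0(C^*_r\Gamma))$. \qed

\section{Every class is an index}\label{sec index}

In this section, we prove Theorem \ref{thm index}. It is well known that an index can be changed by smoothing perturbations of the boundary operator \cite{LP}. We need perturbations by bundle endomorphisms, and we obtain them from Berezin's principle that a sesqui-holomorphic kernel is determined by its values on the diagonal.

\subsection{Toeplitz operators}

Since $\Gamma$ is finitely generated, there is a connected Galois cover $\Sigma$, with group $\Gamma$, of a closed Riemann surface. Let $\cL\to\Sigma$ be the lift of a high power of a positive line bundle. Let $D_0$ be the Dolbeault--Dirac operator twisted by $\cL^{\oplus m}$. By the Bochner--Kodaira formula, we may assume that $D_0^2\geq1$ on $(0,1)$-forms. Then the spectrum of $D_0$ meets $(-1,1)$ at most in $0$. The projection $\Pi$ onto its kernel, the space of holomorphic $L^2$-sections, lies in the equivariant Roe algebra $\cC\cong C^*_r\Gamma\otimes\mathcal K$ of $\Sigma$.

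\begin{lemma}\label{lem toeplitz}
\begin{itemize}
\item[(a)] If the power is high enough, then the unit of $M_m(C^*_r\Gamma)$ is equivalent to a subprojection of $\Pi$.
\item[(b)] The operators $\Pi V\Pi$, for smooth, $\Gamma$-invariant endomorphisms $V$ of $\cL^{\oplus m}$, are dense in $\Pi\cC\Pi$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take a local holomorphic section of the positive line bundle whose norm has a strict maximum. Cutting off a high power of it, we obtain a section $s$ of $\cL$, supported in a small disc, with $\|D_0s\|\leq\|s\|/2$. Its translates have disjoint supports. Placed in each of the $m$ summands, they span the range of a projection $\Pi_0\in\cC$ equivalent to the unit of $M_m(C^*_r\Gamma)$. The claim follows, because $\|(1-\Pi)\Pi_0\|\leq\|D_0\Pi_0\|\leq1/2$.

(b) For $y\in\Sigma$, let $\ev_y\colon\ker D_0\to\ell^2(\Gamma)\otimes\cL_y^{\oplus m}$ be evaluation on the orbit of $y$. By Cauchy's formula, this is the restriction of a bounded, equivariant operator of finite propagation, and it depends holomorphically on $y$. Consider the operators
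\[
\ev_{y'}^*\,a\,\ev_y\in\Pi\cC\Pi,\qquad\text{for linear maps } a\colon\cL_y^{\oplus m}\to\cL_{y'}^{\oplus m}.
\]
They span a dense subspace, since the compression of a continuous, invariant kernel with finite propagation is a norm-convergent integral of them.

Suppose that a bounded functional on $\Pi\cC\Pi$ vanishes on all operators $\Pi V\Pi$. Letting $V$ concentrate on an orbit, we see that it vanishes on $\ev_y^*a\ev_y$. Its value on $\ev_{y'}^*a\ev_y$ defines a section over $\Sigma\times\Sigma$ that is holomorphic in $y$ and antiholomorphic in $y'$. This section is zero on the diagonal, and $\Sigma$ is connected, so it is zero everywhere. The claim follows by the Hahn--Banach theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm index}}

By Lemma \ref{lem toeplitz}(a), we can write $x=[P']-[P]$, for mutually orthogonal projections $P,P'\leq\Pi$ in $\cC$, if $m$ is large. By part (b), there is a smooth, invariant, self-adjoint endomorphism $V$ with
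\[
\|\Pi V\Pi-(2P-\Pi)\|<1/2.
\]
Choose $V'$ in the same way for $P'$. Let $V_s$ be any operator on the segment from $V$ to $2P-\Pi$. The Schur complement of $D_0+\epsilon V_s$ on the range of $\Pi$ is $\epsilon\Pi V_s\Pi+O(\epsilon^2)$. So $D_0+\epsilon V_s$ is invertible for all small $\epsilon>0$, uniformly in $s$. The same holds for $V'$.

On $M=\Sigma\times[0,3]$, let $D$ be the odd operator with even-to-odd part
\[
-\partial_u+D_0+\epsilon V(u),
\]
where $V(u)$ is a smooth path of self-adjoint endomorphisms, equal to $V'$ on $[0,1]$ and to $V$ on $[2,3]$. Its boundary operator is
\[
D_N=(D_0+\epsilon V)\oplus-(D_0+\epsilon V'),
\]
which is invertible.

The index does not change if we deform $V(u)$ linearly to a path in $\Pi\cC\Pi$ that runs along the segment from $2P'-\Pi$ to $2P-\Pi$, because the operators on the two ends stay invertible. The operator on $\Sigma\times\R$ then splits as a direct sum. It is invertible on the ranges of $1-\Pi$ and $\Pi-P-P'$. On the ranges of $P'$ and $P$, it is $-\partial_u$ plus a scalar function that goes from $\epsilon$ to $-\epsilon$, and from $-\epsilon$ to $\epsilon$, respectively. These scalar operators have indices $1$ and $-1$. So $\ind_\Gamma(D)=[P']-[P]=x$.

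Let $h\neq e$ be central, and write $D_\epsilon=D_0+\epsilon V$. By Duhamel's formula and the trace property,
\[
\partial_\epsilon\Tr_h(D_\epsilon e^{-t^2D_\epsilon^2})=\partial_t\bigl(t\Tr_h(Ve^{-t^2D_\epsilon^2})\bigr).
\]
The expression in brackets tends to zero as $t\downarrow0$, by the off-diagonal decay of heat kernels. For small $\epsilon>0$, it also tends to zero as $t\to\infty$. So $\eta_h(D_\epsilon)$ is independent of small $\epsilon>0$, and we compute it by letting $\epsilon\downarrow0$ in
\[
\eta_h(D_\epsilon)=\frac2{\sqrt\pi}\int_0^1\Tr_h(D_\epsilon e^{-t^2D_\epsilon^2})\,dt+\Tr_h\bigl(\sgn(D_\epsilon)\erfc|D_\epsilon|\bigr).
\]
The first term, and the contribution to the second from the spectrum outside $[-1/2,1/2]$, converge to the corresponding quantities for $D_0$. These vanish, because $D_0$ is odd. The spectral projections of $D_\epsilon$ for $(0,1/2]$ and $[-1/2,0)$ converge in norm to the positive and negative spectral projections of $\Pi V\Pi$. Those are equivalent to $P$ and $\Pi-P$. So $\eta_h(D_\epsilon)=\Tr_h(2P-\Pi)$. The same argument applies to $V'$, and we conclude that
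\[
\eta_h(D_N)=2\Tr_h(P)-2\Tr_h(P')=-2\tau_h(x).
\]
This completes the proof. \qed

\end{document}
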